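\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{thm}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}[1]{\operatorname{\mathbf{Pr}}\left[#1\right]}
\newcommand{\Ex}[1]{\operatorname{\mathbf{E}}\left[#1\right]}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}

\begin{document}

\title{Threshold Dispersion in Grids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the dispersion process on $\Z^d$. There are $n$ particles at the
origin, and in each round every particle that shares its site jumps to a random
neighbor. The order of the distance at which the particles come to rest was
known only for $d=1$. We show that in every dimension, with high probability,
the set of visited sites lies between the Euclidean balls of volume $(1-o(1))n$
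and $(2+o(1))n$. The distance is therefore $\Theta(n^{1/d})$, and it is
determined up to a factor of $2^{1/d}$. With infinitely many particles the same
dynamics is Manna's non-abelian sandpile, and we prove that it fixates from
Poisson initial states of any density below $1/2$. Both results extend to
arbitrary thresholds and to a class of rules that includes the stochastic
sandpile. The same potential function shows that the conserved lattice gas
freezes below density $1/(2d)$.
\end{abstract}

\section{Introduction}

Spreading a crowd over a network is a basic task in distributed systems, whether
the crowd consists of jobs, robots or radio users. The simplest rule for it needs
no communication and no tie-breaking: whoever finds its site crowded leaves in a
random direction. Cooper, McDowell, Radzik, Rivera and Shiraga~\cite{CMRRS} call
this the \emph{dispersion process}. In each round, all particles that are not
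alone jump to independent uniformly chosen neighbors, and the process ends when
all particles are alone. Physicists know the same dynamics as Manna's two-state
sandpile~\cite{Manna}, which has given its name to a universality class of phase
transitions~\cite{Luebeck}.

What makes this rule hard to analyze is that it overshoots. A crowded site loses
all of its particles, including the one it could have kept, so the number of
settled particles is not monotone. Moreover, the outcome depends on timing. A
third particle that arrives just before a pair leaves is swept along, and one that
arrives just afterwards stays. The process thus lacks the abelian property on
which most rigorous work on sandpiles and internal aggregation rests.

Two basic questions about the process on $\Z^d$ have, to our knowledge, remained
open for every $d\ge 2$. The first asks how far $n$ particles spread from the
origin. Counting sites gives the lower bound $\Omega(n^{1/d})$, and Frieze and
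Pegden~\cite{FP} proved a matching upper bound on the line. The second asks
whether an infinite system of small positive density comes to rest. This paper
answers both.

\paragraph{Contribution.}
We allow any integer threshold $T\ge1$ and call a site overloaded if it holds more
than $T$ particles. The dispersion process has $T=1$. Our results say that,
however much the overloaded sites overshoot, at most half of the capacity is lost.

Section~\ref{sec:model} defines the model and a potential function. In
Section~\ref{sec:source} we start with $n$ particles at the origin. With high
probability, the visited set contains the ball of volume $(1-o(1))n/T$ and is
contained in the ball of volume $(2+o(1))n/T$. For the dispersion process in the
plane, the final radius is thus asymptotically between $\sqrt{n/\pi}$ and
$\sqrt{2n/\pi}$. The total number of moves is $\Theta(n^{1+2/d})$. These bounds
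hold even if an adaptive adversary decides which overloaded site acts next and how
many particles leave it. The outer ball is the main result. The inner ball follows
from a classical argument.

In Section~\ref{sec:density} the initial loads are i.i.d.\ with mean below $T/2$
and finite third moment. We show that the expected number of moves per site is
finite. This gives an absorbing phase for Manna's model in every dimension. It
also shows that the critical density of the abelian stochastic sandpile is at
least $1/2$ in every dimension, a bound previously known for $d=1$. Finally, the
conserved lattice gas freezes below density $1/(2d)$.

Our argument resembles the analysis of threshold load balancing by Hoefer and
Sauerwald~\cite{HS}. They fix a balanced target state, match the surplus tokens to
the holes of that state, and let the tokens run as unstopped random walks.
Progress is credited even when a hole is filled by the wrong token. Overshooting
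creates what they call excess walks, which they keep rare by damping the
migration. We cannot damp, since in the dispersion process every crowded site
overshoots. Instead, we match the particles fractionally to a target that fills
each site to at most $T/2$. The potential is the energy of the cheapest such
matching, viewed as a flow, so the matching is revised after every move. The first
particles to leave a site then gain enough to pay for the last ones. A truncated
version of this potential confines all but a few particles to the target, and a
charging argument for unstopped walks stops the rest.

\paragraph{Related Work.}
Cooper et al.~\cite{CMRRS} analyze dispersion on complete graphs, trees, grids and
Cayley graphs. On the complete graph the dispersion time changes from logarithmic
to exponential at density $1/2$, and the critical window is described
in~\cite{DMP,DMPS}. On the line they bound the distance by $O(n\log n)$, which was
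improved to $O(n)$ in~\cite{FP}. Our bound there is $(1+o(1))n$. On $\Z^2$ they
show that $2\omega n^2\log n$ rounds suffice with probability $1-O(1/\omega)$.
Their proof counts the meetings of two particles as returns of a single random
walk, and it loses logarithmic factors. We borrow this device in
Lemma~\ref{lem:shell}, at a stage where such losses are harmless.

If only the surplus leaves a site, the process is internal diffusion limited
aggregation. Its limit shape is a ball by the theorem of Lawler, Bramson and
Griffeath~\cite{LBG}, whose argument we reuse for the inner bound. Running times
on finite graphs are studied in~\cite{HS,RSSS}. Our target state for a single
source is the divisible sandpile of Levine and Peres~\cite{LP}.

The stochastic sandpile is the abelian variant of Manna's model in which exactly
two particles leave. On $\Z$, Rolla and Sidoravicius~\cite{RS} proved that its
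critical density is at least $1/4$, and Podder and Rolla~\cite{PR} raised this to
$1/2$. For $d\ge2$ it is positive~\cite{ST,CFT} and less than one~\cite{CFT}.
Sharper results are available for related abelian models on the
line~\cite{HJJ,BKU}. All these works concern abelian dynamics. The conserved
lattice gas~\cite{RPV} is another non-abelian model. It freezes below density
$1/2$ on the line (see~\cite{AGLS}), and simulations put its critical density in
the plane near $0.33$~\cite{ERSS}. We know of no earlier proof of a frozen phase
for $d\ge2$.

Our untruncated potential is a squared discrete $H^{-1}$ norm, a standard tool for
nonlinear diffusion equations~\cite{Brezis}. Coppersmith, Tetali and
Winkler~\cite{CTW} used a related potential, built from hitting times, for two
walks scheduled by an adversary.

\section{Model}
\label{sec:model}

\paragraph{Definition and Potential.}
Fix integers $d,T\ge1$. The positive constants $c,C$ depend only on $d$ and $T$
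and may change from line to line. We write $B_r=\{x\in\Z^d:|x|<r\}$, where
$|\cdot|$ is the Euclidean norm, and $\omega_d$ for the volume of the unit ball.
``With high probability'' means with probability tending to one as $n\to\infty$.

A \emph{state} $\eta$ assigns to each site of $\Z^d$ its number of particles, or
\emph{load}. A site $x$ is \emph{overloaded} if $\eta(x)>T$, and a state without
overloaded sites is \emph{balanced}. An \emph{operation} selects an overloaded
site and $j$ particles on it, where $1\le j\le T+1$. These particles jump, one
after another, to independent uniformly chosen neighbors. Each jump is a
\emph{move}. A \emph{run} is a sequence of operations that starts from finitely
many particles. The next operation, or the decision to stop, may depend on the
past and on additional randomness, but not on future jumps. A run is
\emph{complete} if it stops only in a balanced state. We denote by $u(x)$ the
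number of moves made from $x$, and we put $U=\sum_xu(x)$.

A \emph{local rule} is a function $\kappa$ with $\kappa(k)=0$ for $k\le T$ and
$1\le\kappa(k)\le k$ for $k>T$. When a site of load $k$ is updated, $\kappa(k)$ of
its particles jump independently. Sites are updated either simultaneously in
rounds or at the rings of independent Poisson clocks of rate one. For $T=1$ and
$k\ge2$, the choice $\kappa(k)=k$ gives the dispersion process and Manna's model,
$\kappa(k)=2$ gives the stochastic sandpile, and $\kappa(k)=k-1$ gives internal
aggregation.

With finitely many particles, every local rule yields a complete run. Indeed, move
the $\kappa(k)$ selected particles singly until at most $T+1$ of them remain, and
move those in one operation. The site is overloaded at the start of each of these
operations. In a simultaneous round, first select the particles at all sites and
then treat the sites in turn. Particles that arrive early only increase the load.

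Let $V=\{x\in\Z^d:\max_i|x_i|<\ell\}$ for an integer $\ell\ge1$. A \emph{run in
$V$} operates only at sites of $V$, so a particle that leaves $V$ never moves
again. Functions on $V$ are extended by zero, and $\ip{\cdot}{\cdot}$ and
$\|\cdot\|$ denote the Euclidean inner product and norm on $\mathbb R^V$. Let
\[
 \Delta f(x)=\frac1{2d}\sum_{y\sim x}\bigl(f(y)-f(x)\bigr),
\]
and for $f_1,f_2\in\mathbb R^V$ let
\[
 D(f_1,f_2)=\ip{-\Delta f_1}{f_2}
 =\frac1{2d}\sum_{\{x,y\}}\bigl(f_1(x)-f_1(y)\bigr)\bigl(f_2(x)-f_2(y)\bigr),
\]
where the sum runs over the edges of $\Z^d$. The Green operator $G$ is the inverse
of $-\Delta$ on $\mathbb R^V$.

A \emph{target of level $\theta$} is a function $b\in\mathbb R^V$ with
$b\le\theta$. We always take $0\le\theta\le T/2$. Let $F$ be convex and
continuously differentiable, with $F(0)=0$ and $F'\ge0$. The \emph{potential} of a
state $\eta$, restricted to $V$, is
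\begin{equation}\label{eq:potential}
 \Phi_F(\eta)=\ip{b-\eta}{F(h)}=D(h,F(h)),\qquad\text{where } h=G(b-\eta).
\end{equation}
It is nonnegative because $F$ is nondecreasing. For $F(s)=s$ we write $\Phi$. By
Thomson's principle, $\Phi(\eta)/(2d)$ is the least energy of a flow that carries
$\eta$ to $b$, where the flow may enter and leave $V$ freely.

\paragraph{Random Walks.}
We give each particle an independent infinite simple random walk, its \emph{free
walk}, and let it take the next step of this walk whenever it moves. Given the
history of a finite run, the unused parts of the free walks are again independent
simple random walks. A walk leaves $V$ after at most $d\ell^2$ steps in
expectation, as one sees from its first coordinate. So every run in $V$ with $n$
particles satisfies
\begin{equation}\label{eq:moves}
 \Ex{U}\le d\ell^2n .
\end{equation}
In particular, such a run is almost surely finite. Since it also has finitely many
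possible states, we may sum conditional expected increments over the whole run.

We use two standard estimates for a simple random walk $(Y_t)$, see~\cite{LL}. For
$t\ge1$, $z\in\Z^d$ and $a>0$,
\begin{equation}\label{eq:walk}
 \Pro{Y_t=z}\le Ct^{-d/2},\qquad
 \Pro{\max_{i\le t}|Y_i-Y_0|\ge a}\le Ce^{-ca^2/t}.
\end{equation}

A move from $x\in V$ to $y$ adds the function $g_{xy}=G(\delta_x-\delta_y)$ to
$h$. Here $\delta_y$ is the indicator of $y$, which is zero on $V$ if $y\notin V$.
The next lemma collects the facts about $G$ that we need. It is proved in the
Appendix.

\begin{lem}\label{lem:green}
Let $x\in V$, $y\sim x$ and $f\in\mathbb R^V$.
\begin{itemize}
\item[(a)] $\frac1{2d}\sum_{z\sim x}g_{xz}=\delta_x$.
\item[(b)] $g_{xy}(x)-g_{xy}(y)\le2$, and $|g_{xy}|\le2$ everywhere.
\item[(c)] $\|g_{xy}\|^2\le C\ell$ and $\|f\|^2\le C\ell^2D(f,f)$.
\end{itemize}
\end{lem}

\section{Dispersion from a Single Source}
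\label{sec:source}

Throughout this section, $n$ particles start at the origin and $n$ is sufficiently
large. We define $R$ and $L$ by
\[
 \omega_dR^d=\frac{2n}{T},\qquad L=R^{1-1/(6d+24)} .
\]

\begin{thm}\label{thm:outer}
For every complete run, with probability at least $1-R^{-1/25}$, a balanced state
is reached and no particle ever leaves $B_{R+CL}$.
\end{thm}

The proof rests on the following lemma, which holds for arbitrary states. It shows
that an operation does not increase the expected potential, up to an error caused
by the curvature of $F$.

\begin{lem}\label{lem:drift}
Let $b$ be a target of level $\theta$, and let $F'$ be $\gamma$-Lipschitz. An
operation that moves $j$ particles from $x\in V$ changes $\Phi_F$ in conditional
expectation by at most
\[
 -j\,(T-2\theta)\,F'(h(x))+Cj\gamma\ell ,
\]
where $h$ is evaluated before the operation.
\end{lem}

\begin{proof}
We first consider a single move from a site $x$ of load $k\ge1$ to a uniformly
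chosen neighbor $y$. Write $g=g_{xy}$. The move adds $\delta_x-\delta_y$ to
$b-\eta$ and $g$ to $h$. By~\eqref{eq:potential}, the potential changes by
\begin{equation}\label{eq:change}
 \ip{b-\eta}{F(h+g)-F(h)}
 +\Bigl(F\bigl(h(x)+g(x)\bigr)-F\bigl(h(y)+g(y)\bigr)\Bigr).
\end{equation}
This is also correct for $y\notin V$, since $F(0)=0$.

For the first term, write $F(h+g)-F(h)=F'(h)g+q$. Convexity and the Lipschitz
condition give $0\le q\le\gamma g^2/2$. As $b-\eta\le\theta$,
Lemma~\ref{lem:green}(c) yields
$\ip{b-\eta}{q}\le\theta\gamma\|g\|^2/2\le C\gamma\ell$. By
Lemma~\ref{lem:green}(a), the expectation of the first term is therefore at most
\[
 (b(x)-k)F'(h(x))+C\gamma\ell .
\]

For the second term we expand both values of $F$ around $h(x)$. Since $|g|\le2$
and $F$ is convex,
\begin{align*}
 F\bigl(h(x)+g(x)\bigr)&\le F(h(x))+F'(h(x))\,g(x)+2\gamma,\\
 F\bigl(h(y)+g(y)\bigr)&\ge F(h(x))+F'(h(x))\bigl(h(y)+g(y)-h(x)\bigr).
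\end{align*}
We have $g(x)-g(y)\le2$, and the mean of $h(x)-h(y)$ is $-\Delta h(x)=b(x)-k$. So
the second term has expectation at most $(2+b(x)-k)F'(h(x))+2\gamma$. Altogether,
the expected change in one move is at most
\begin{equation}\label{eq:single}
 2\,(1+\theta-k)\,F'(h(x))+C\gamma\ell .
\end{equation}

Now consider an operation, and let $h_i$ be the function $h$ after $i$ of its
moves, $0\le i<j$. At that time the load of $x$ is at least $T+1-i$.
By~\eqref{eq:single}, the next move contributes at most
$2(\theta-T+i)F'(h_i(x))+C\gamma\ell$. Since $|h_i(x)-h_0(x)|\le2T$, replacing
$h_i$ by $h_0$ in this expression costs at most $C\gamma$. Finally, $j\le T+1$
gives
\[
 \sum_{i=0}^{j-1}2(\theta-T+i)=j\,(2\theta-2T+j-1)\le-j\,(T-2\theta).\qedhere
\]
\end{proof}

For the rest of this section we set $\ell=\lceil2R\rceil$ and stop the given
complete run after the first operation in which a particle leaves $V$, if there is
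one. The result is a run in $V$, which we call the \emph{stopped run}. All
quantities below refer to it. If no particle leaves $V$, it is the whole run and
ends in a balanced state. By~\eqref{eq:moves} it makes $O(R^{d+2})$ moves in
expectation. We show next that far fewer moves start outside the ball of
radius~$R$.

\begin{lem}\label{lem:bulk}
There is a constant $c_0$ such that
$\sum_{|x|\ge R+c_0}\Ex{u(x)}\le CR^{d+5/3}$.
\end{lem}

\begin{proof}
Multiplying the function of Lemma~\ref{lem:sandpile} by $T/2$, we obtain $w\ge0$
that vanishes outside $B_{R+c_0}\subset V$ and satisfies
$n\delta_0+\Delta w\le T/2$. We use the target $b=n\delta_0+\Delta w$ on $V$, of
level $T/2$. In the initial state, $h=G\Delta w=-w\le0$. Let
\[
 H=R^{5/3},\qquad F(s)=\int_0^s\min\{1,t^+/H\}\,dt .
\]
Then the initial potential is zero and $F'$ is $1/H$-Lipschitz. Let $\eta^*$ be
the final state and $h^*=G(b-\eta^*)$. Lemma~\ref{lem:drift} and~\eqref{eq:moves}
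give
\[
 \Ex{\Phi_F(\eta^*)}\le\frac{C\ell}{H}\Ex{U}\le\frac{CR^{d+3}}{H}.
\]

Put $f=(h^*-H)^+$. Along any edge, the increments of $h^*$ and $F(h^*)$ have a
nonnegative product. Both are at least as large in absolute value as the increment
of $f$, because $F'=1$ on $[H,\infty)$. Hence $D(f,f)\le\Phi_F(\eta^*)$. The
Cauchy--Schwarz inequality and Lemma~\ref{lem:green}(c) now yield
\[
 \sum_{x\in V}\Ex{f(x)}
 \le\Bigl(|V|\cdot C\ell^2\,\Ex{\Phi_F(\eta^*)}\Bigr)^{1/2}
 \le C\Bigl(\frac{R^{2d+5}}{H}\Bigr)^{1/2}=CR^{d+5/3}.
\]

By Lemma~\ref{lem:green}(a), a move from $x$ increases $h$ by $\delta_x$ in
conditional expectation. Therefore $\Ex{h^*}=-w+\Ex{u}$. At every $x\in V$ with
$w(x)=0$ this gives $\Ex{u(x)}\le H+\Ex{f(x)}$. The lemma follows by summing over
these sites.
\end{proof}

Let $N(r)$ be the number of particles that ever visit a site outside $B_r$.
Lemma~\ref{lem:bulk} will show that $N(R+2L)$ is much smaller than $n$. These few
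particles could still push each other far away. To exclude this, we charge their
moves to meetings of pairs. Set
\[
 s=\bigl\lfloor L^2/\log^2R\bigr\rfloor,\qquad
 S=\bigl\lceil R^2\log^2R\bigr\rceil,\qquad K=L^{d+2}/R^2 .
\]
Let $\mathcal A$ be the event that every free walk leaves $V$ within $S$ steps,
and that, among its first $S$ steps, no stretch of at most $s$ steps has
displacement $L-1$ or more. From any site of $V$, a walk leaves $V$ within
$2d\ell^2$ steps with probability at least $1/2$. Together with~\eqref{eq:walk}
and a union bound, this gives
\begin{equation}\label{eq:good}
 \Pro{\mathcal A^c}
 \le n\bigl(2^{-\lfloor S/(2d\ell^2)\rfloor}+CSe^{-cL^2/s}\bigr)
 \le e^{-c\log^2R}.
\end{equation}

\begin{lem}\label{lem:shell}
For all real $r,M>0$,
\[
 \Ex{N(r+2L)\,\mathbf 1_{\mathcal A\cap\{N(r)\le M\}}}
 \le C\,\frac{M^2}{K}\,\log^{d+4}R .
\]
\end{lem}

\begin{proof}
We measure time in single moves. Call a pair of distinct particles \emph{early} if
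both are among the first $\lfloor M\rfloor$ particles to leave $B_r$. This is
decided at the time $\tau$ at which the later of the two first leaves $B_r$. Let
$Y_t$ be the difference of their positions when the two together have made $t$
moves after $\tau$. If the run ends, we continue $(Y_t)$ with independent steps.
The particle that moves is chosen before its step is revealed, and steps are
symmetric. So, given the history up to $\tau$, the sequence $(Y_t)$ is a simple
random walk.

A \emph{meeting} consists of an early pair and an index $t\in[s,2S]$ with $Y_t=0$.
Let $Z$ be the number of meetings. There are at most $M^2$ early pairs,
so~\eqref{eq:walk} gives $\Ex{Z}\le CM^2Ss^{-d/2}$.

Now assume that $\mathcal A$ holds and $N(r)\le M$. Consider an operation at a
site outside $B_{r+L}$. Take the particle that moves first and any other particle
on this site, which exists because the site is overloaded. They form an early
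pair. At time $\tau$, one of the two was in $B_{r+1}$. It has since been displaced
by at least $L-1$, and so it has made more than $s$ moves. Moreover, no particle
makes more than $S$ moves in total. Thus the start of the operation is a meeting.
Different operations give different meetings, since the index $t$ of the pair
increases with the first move of the operation. Consequently, at most $(T+1)Z$
moves start outside $B_{r+L}$.

On the other hand, consider a particle that leaves $B_{r+2L}$. Look at the stretch
of its path that begins just after its last preceding visit to $B_{r+L}$. This
stretch has displacement at least $L-1$, so it contains more than $s$ moves, all
starting outside $B_{r+L}$. Hence $s\,N(r+2L)\le(T+1)Z$. The expectation in the
lemma is therefore at most $CM^2Ss^{-1-d/2}\le CM^2K^{-1}\log^{d+4}R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:outer}]
Put $r_i=R+2iL$. Choose a smooth radial function $\chi:\mathbb R^d\to[0,1]$ that
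is $0$ for $|x|\le R+L$, is $1$ for $|x|\ge r_1$, and has second derivatives
bounded by $C/L^2$. Then $|\Delta\chi|\le C/L^2$, and $\Delta\chi=0$ on
$B_{R+c_0}$. Follow each particle until it first leaves $B_{r_1}$ or the run ends.
Its value of $\chi$ starts at $0$, and a move from $x$ changes this value by
$\Delta\chi(x)$ in expectation. Summing over the particles and applying
Lemma~\ref{lem:bulk}, we get
\[
 \Ex{N(r_1)}\le\sum_x|\Delta\chi(x)|\,\Ex{u(x)}
 \le\frac{CR^{d+5/3}}{L^2}=CKR^{-1/6},
\]
where the last step uses $L^{d+4}=R^{d+4-1/6}$.

Let $M_i=KR^{-1/8-(i-1)/12}$. Markov's inequality gives
$\Pro{N(r_1)>M_1}\le CR^{-1/24}$. For $i\ge1$, Markov's inequality and
Lemma~\ref{lem:shell} give
\begin{align*}
 \Pro{\mathcal A,\ N(r_i)\le M_i,\ N(r_{i+1})>M_{i+1}}
 &\le\frac{CM_i^2}{KM_{i+1}}\log^{d+4}R\\
 &\le CR^{-1/24}\log^{d+4}R .
\end{align*}
Since $K\le R^d$, we have $M_{12d+1}<1$. Adding the first $12d+1$ error
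probabilities and~\eqref{eq:good}, we find that $N(r_{12d+1})=0$ with probability
at least $1-R^{-1/25}$. As $r_{12d+1}<\ell$, no particle leaves $V$ on this event.
The stopped run is then the whole run and ends in a balanced state.
\end{proof}

The next theorem shows that the volume in Theorem~\ref{thm:outer} is tight up to a
factor of two, for every run. Its proof is the argument of~\cite{LBG}, which needs
only that the final state is balanced.

\begin{thm}\label{thm:inner}
For every complete run and every fixed $\varepsilon\in(0,1)$, with high
probability every site in the origin-centered ball of volume
$(1-\varepsilon)^{d+1}n/T$ is visited.
\end{thm}

\begin{proof}
Define $r$ by $T\omega_dr^d=(1-\varepsilon)n$ and fix $z\in B_{(1-\varepsilon)r}$.
Let $G_r$ be the Green function of the walk killed on leaving $B_r$. A walk from
$y$ hits $z$ before leaving $B_r$ with probability $p(y)=G_r(y,z)/G_r(z,z)$. Put
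$\mu=np(0)$. By Lemma~\ref{lem:meanvalue},
\begin{equation}\label{eq:mean}
 T\sum_{y\in B_r}p(y)\le(1-\varepsilon)\mu .
\end{equation}
The sum $\sum_yG_r(y,z)$ is the expected exit time from $z$, which is at least
$r^2-|z|^2\ge\varepsilon r^2$. Projection onto the first coordinate gives
$G_r(z,z)\le Cr$. So~\eqref{eq:mean} also implies $\mu\ge c\varepsilon r$.

Let $X$ be the number of free walks that hit $z$ before leaving $B_r$. Let $X'$ be
the number of particles that end the stopped run in $B_r$ and whose unused walk
hits $z$ before leaving $B_r$. If $z$ is not visited, then $X\le X'$. The variable
$X$ is binomial with mean $\mu$. Given any history that ends in a balanced state,
$X'$ is a sum of independent indicators, and by~\eqref{eq:mean} its mean is at
most $(1-\varepsilon)\mu$. We apply Chernoff bounds to both variables at the value
$(1-\varepsilon/2)\mu$. The probability that the final state is balanced and $z$
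is not visited is then at most $2e^{-c\varepsilon^2\mu}\le2e^{-c\varepsilon^3r}$.
A union bound over $z$ and Theorem~\ref{thm:outer} complete the proof.
\end{proof}

\begin{cor}\label{cor:distance}
For every complete run, with high probability the largest final distance of a
particle from the origin lies between $(1-o(1))2^{-1/d}R$ and $(1+o(1))R$, and the
number of moves is $\Theta(n^{1+2/d})$. In particular, the dispersion distance on
$\Z^d$ is $\Theta(n^{1/d})$.
\end{cor}

\begin{proof}
The upper bound on the distance is Theorem~\ref{thm:outer}. The lower bound holds
because each site ends with at most $T$ particles. For the same two reasons, the
final value of $Q=\sum_x|x|^2\eta(x)$ is $\Theta(nR^2)$ with high probability. In
the stopped run, $Q$ minus the number of moves made so far is a martingale that
starts at zero and has increments bounded by $2\ell$. By~\eqref{eq:moves}, its
final variance is at most $CnR^4$. Chebyshev's inequality shows that
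$U=Q+o(nR^2)$ with high probability.
\end{proof}

\section{Dispersion at Positive Density}
\label{sec:density}

We now turn to local rules with infinitely many particles. To construct the
process, attach an independent sequence of random directions to each update of
each site. Information travels only along chains of updates at neighboring sites
and increasing times. With simultaneous updates, such a chain has length at most
$t$ by time $t$. With Poisson clocks, the expected number of chains of length $k$
that reach a given site by time $t$ is at most $(Ct)^k/k!$. In both cases, the
history of a site $x$ up to time $t$ is determined by the initial loads, clocks
and directions within an almost surely finite distance $\xi_t(x)$. The process
\emph{fixates} if every site sees only finitely many moves.

\begin{thm}\label{thm:fixation}
Let the initial loads be i.i.d.\ with mean $\rho<T/2$ and finite third moment. For
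every local rule, with simultaneous updates or with Poisson clocks, we have
$\Ex{u(0)}<\infty$. In particular, the process fixates almost surely.
\end{thm}

Here no truncation of the potential is needed. It suffices to match the particles
to holes at bounded cost per site, which we do greedily along lines.

\begin{lem}\label{lem:target}
Let the loads $\eta(x)$ be i.i.d.\ with mean $\rho<\theta$ and finite third
moment. There is a constant $A$, independent of $\ell$, and a target $b=b(\eta)$
of level $\theta$ with $\Ex{\Phi(\eta)}\le A|V|$.
\end{lem}

\begin{proof}
Let $e_1$ be the first unit vector. Set $J=0$ outside $V$. For $x\in V$, in
increasing order of $x_1$, define
\[
 J(x)=\bigl(J(x-e_1)+\eta(x)-\theta\bigr)^+,\qquad
 b(x)=\eta(x)+J(x-e_1)-J(x).
\]
Then $b\le\theta$. Summation by parts and the Cauchy--Schwarz inequality give
\[
 \Phi(\eta)=\ip{b-\eta}{h}=\sum_{x\in V}J(x)\bigl(h(x+e_1)-h(x)\bigr)
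 \le\|J\|\sqrt{2d\,D(h,h)} .
\]
Since $D(h,h)=\Phi(\eta)$, we obtain $\Phi(\eta)\le2d\|J\|^2$. Unrolling the
recursion shows that
\[
 J(x)\le\sup_{k\ge0}\ \sum_{i=0}^{k-1}\bigl(\eta(x-ie_1)-\theta\bigr).
\]
The law of the right side does not depend on $x$ or $\ell$, and it has a finite
second moment by Lemma~\ref{lem:queue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixation}]
Fix $\theta\in(\rho,T/2)$. Delete the particles that start outside $V$ and update
only the sites of $V$, keeping the same clocks and directions. This gives a run in
$V$, with $U_V$ moves, say. We condition on the initial state $\eta$ and apply
Lemma~\ref{lem:drift} with $F(s)=s$, $\gamma=0$ and the target from
Lemma~\ref{lem:target}. Because the final potential is nonnegative,
\begin{equation}\label{eq:volume}
 \Ex{U_V}\le\frac{\Ex{\Phi(\eta)}}{T-2\theta}\le\frac{A|V|}{T-2\theta}.
\end{equation}

Let $u_t(x)$ be the number of moves from $x$ up to time $t$ in the infinite
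system, and fix $a>0$. Suppose that $x$ has distance more than $a$ from the
complement of $V$ and that $\xi_t(x)\le a$. Then the two systems agree at $x$ up
to time $t$. As $\ell\to\infty$, the fraction of sites in $V$ that have this
distance tends to one. Translation invariance and~\eqref{eq:volume} therefore give
\[
 \Ex{u_t(0)\,\mathbf 1_{\{\xi_t(0)\le a\}}}\le\frac{A}{T-2\theta}.
\]
The theorem follows by letting first $a$ and then $t$ tend to infinity.
\end{proof}

\begin{cor}
For every $d\ge1$, Manna's model and the stochastic sandpile on $\Z^d$ fixate
almost surely from i.i.d.\ Poisson loads of any mean below $1/2$.
\end{cor}

The same potential applies when particles exclude each other. In the
\emph{conserved lattice gas}, also called the facilitated exclusion process, each
site holds at most one particle. A particle is \emph{active} if some neighboring
site is occupied. An active particle jumps to each empty neighbor at rate
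$1/(2d)$.

\begin{thm}\label{thm:gas}
Let the sites of $\Z^d$ be occupied independently with probability $\rho<1/(2d)$.
Then the conserved lattice gas satisfies $\Ex{u(0)}<\infty$ and fixates almost
surely.
\end{thm}

\begin{proof}
Fix $\theta\in(\rho,1/(2d))$ and take the target from Lemma~\ref{lem:target}.
Consider the gas in $V$, where sites outside $V$ are always empty and particles
that leave are deleted. Let $W$ be the current set of sites with an active
particle. By Lemma~\ref{lem:green}(b), a jump from $x$ to $y$ changes $\Phi$ by
\[
 2\bigl(h(x)-h(y)\bigr)+g_{xy}(x)-g_{xy}(y)\le2\bigl(h(x)-h(y)\bigr)+2 .
\]
We sum this over $x\in W$ and empty $y\sim x$, with weight $1/(2d)$. Two adjacent
particles are both active, so the terms $h(x)-h(y)$ with $x\in W$ and occupied
$y\sim x$ cancel in pairs. We may therefore include them in the sum. Each
$x\in W$ has at most $2d-1$ empty neighbors and satisfies
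$-\Delta h(x)=b(x)-1$. Hence the drift of $\Phi$ is at most
\[
 \sum_{x\in W}\Bigl(2\bigl(b(x)-1\bigr)+2\Bigl(1-\frac1{2d}\Bigr)\Bigr)
 \le-\Bigl(\frac1d-2\theta\Bigr)|W| .
\]
Jumps occur at total rate at most $|W|$, so their expected number is at most
$A|V|/(1/d-2\theta)$.

The infinite system is constructed from Poisson clocks on the directed edges. Each
ring depends only on sites within distance one of its edge, so the distances
$\xi_t(x)$ are again almost surely finite. The passage to infinite volume is then
the same as in the proof of Theorem~\ref{thm:fixation}.
\end{proof}

\section{Conclusion}

We have shown that the dispersion distance on $\Z^d$ is $\Theta(n^{1/d})$, with
constants that differ by a factor of $2^{1/d}$, and that the infinite system
fixates below density $1/2$. Both results come from matching the particles to a
half-full target state.

Our bounds do not give a limit shape for the dispersion process. Proving that the
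visited set approaches a ball of a definite density remains the main open problem.
The number of rounds is also undetermined, since Corollary~\ref{cor:distance}
only places it between $\Omega(n^{2/d})$ and $O(n^{1+2/d})$. Finally, the
transition on the complete graph suggests that the constant $1/2$ is sharp as
$d\to\infty$, but we have not proved this.

\appendix
\section{Appendix}
\subsection{Cited Lemmas and a Deferred Proof}

\begin{lem}[\cite{LP}]\label{lem:sandpile}
There is a constant $c_0=c_0(d)$ such that, for every $R\ge1$, some function
$w:\Z^d\to[0,\infty)$ vanishes outside $B_{R+c_0}$ and satisfies
$\omega_dR^d\,\delta_0+\Delta w\le1$.
\end{lem}

For $d\ge2$, take the odometer of the divisible sandpile with mass $\omega_dR^d$
at the origin. It vanishes outside the set of fully occupied sites, and this set
lies in $B_{R+c_0}$ by~\cite[Theorem~1.3]{LP}. For $d=1$, take
$w(x)=((R-|x|)^+)^2$.

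\begin{lem}[\cite{LBG}]\label{lem:meanvalue}
Fix $\varepsilon\in(0,1)$, and let $G_r$ be the Green function of simple random
walk killed on leaving $B_r$. For all sufficiently large $r$ and all
$z\in B_{(1-\varepsilon)r}$,
\[
 \sum_{y\in B_r}G_r(y,z)\le\omega_dr^d\,G_r(0,z).
\]
\end{lem}

For $d\ge2$ this is~\cite[Lemma~3]{LBG}. For $d=1$ it follows from
$G_r(0,z)=\lceil r\rceil-|z|$ and $\sum_yG_r(y,z)=\lceil r\rceil^2-z^2$.

\begin{lem}[\cite{KW}]\label{lem:queue}
Let $X_1,X_2,\dots$ be i.i.d.\ with $\Ex{X_1}<0$ and $\Ex{|X_1|^3}<\infty$. Then
$\sup_{k\ge0}(X_1+\dots+X_k)$ has a finite second moment.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:green}]
(a) On $V$, the average of $\delta_x-\delta_z$ over $z\sim x$ equals
$-\Delta\delta_x$. Now apply $G$.

(b) Let $\lambda(\zeta)=\frac1d\sum_i(1-\cos\zeta_i)$, and let integrals be taken
with respect to the uniform probability measure on $[-\pi,\pi]^d$. For finitely
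supported $f$ we have $D(f,f)=\int\lambda|\hat f|^2$. If $x$ and $y$ differ in
coordinate $i$, Fourier inversion and the Cauchy--Schwarz inequality give
\[
 \bigl(f(x)-f(y)\bigr)^2
 \le D(f,f)\int\frac{2(1-\cos\zeta_i)}{\lambda(\zeta)}=2D(f,f).
\]
The last equality holds because the integral does not depend on $i$, and the
average of the integrands over $i$ is $2$. For $g=g_{xy}$ we have
$D(g,g)=\ip{\delta_x-\delta_y}{g}=g(x)-g(y)$. Hence $g(x)-g(y)\le2$.

The kernel of $G$ is symmetric and satisfies $G(z,z')\le G(z,z)$, so
$g(x)\ge0\ge g(y)$. Moreover, $g$ is harmonic on $V\setminus\{x,y\}$ and zero
outside $V$. The maximum principle gives $g(y)\le g\le g(x)$, and thus $|g|\le2$.

(c) The operator $-\Delta$ on $\mathbb R^V$ has the orthonormal eigenbasis
\[
 \varphi_k(z)=\ell^{-d/2}\prod_{i=1}^d\sin\frac{\pi k_i(z_i+\ell)}{2\ell},
 \qquad k\in\{1,\dots,2\ell-1\}^d,
\]
with eigenvalues $\lambda_k=\lambda(\pi k/(2\ell))\ge c|k|^2/\ell^2$. This proves
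the second inequality. The formula for $\varphi_k$ vanishes at the outer neighbors
of $V$. So $|\varphi_k(x)-\varphi_k(y)|\le C\ell^{-d/2}|k|/\ell$ whether or not
$y\in V$, and
\[
 \|g_{xy}\|^2=\sum_k\frac{(\varphi_k(x)-\varphi_k(y))^2}{\lambda_k^2}
 \le C\ell^{2-d}\sum_k\frac1{k_1^2}\le C\ell .\qedhere
\]
\end{proof}

\end{document}
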